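\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\Hb}{\overline{\mathbb H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\ML}{{\mathcal{ML}}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

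\begin{document}

\title[Interpolation by Complex Earthquakes]{The Earthquake Theorem for Complex Earthquakes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Thurston's earthquake theorem to complex time. Given two points of the Teichm\"uller space of a closed surface and two distinct times in the closed upper half plane, there is at most one complex earthquake which passes through these points at these times. It exists exactly when the inequality of the Schwarz lemma holds strictly. The same is true if a tangent vector is prescribed at an interior time. Complex earthquakes therefore parameterize the open unit ball bundle of the Teichm\"uller metric, whose boundary consists of the Teichm\"uller disks.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Two classical theorems join a pair of points in the Teichm\"uller space $\cT$ of a closed oriented surface $S$ of genus $g\geq 2$. By Teichm\"uller's theorem, two distinct Riemann surfaces lie on a unique Teichm\"uller disk. By Thurston's earthquake theorem \cite{ker:nielsen,thu}, two hyperbolic surfaces differ by a unique right earthquake, and by a unique left one, along a measured lamination $\lambda\in\ML$.

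In 1998 McMullen \cite{mcm} showed that an earthquake path $x\mapsto\tw_{x\lambda}X$ is continued analytically by grafting. With a suitable choice of the direction of twisting, the {\it complex earthquake}
\begin{equation}\label{eq:eq}
f_{X,\lambda}(x+iy)=\gr_{y\lambda}(\tw_{x\lambda}X),\qquad (X,\lambda)\in\cT\times\ML,
\end{equation}
is holomorphic on the upper half plane $\Hy$ and continuous on $\Hb=\Hy\cup\R$. For one-dimensional Teichm\"uller spaces he proved that it extends to an isomorphism from a larger domain onto the whole space, if $\lambda\neq0$. In arbitrary genus, Scannell and Wolf \cite{s-w} proved that $X\mapsto\gr_\lambda X$ is a diffeomorphism of $\cT$, and Dumas and Wolf \cite{d-w} proved that $\lambda\mapsto\gr_\lambda X$ is a homeomorphism from $\ML$ to $\cT$.

This raises the question whether the earthquake theorem holds in complex time. Given distinct $\zeta_1,\zeta_2\in\Hb$ and $Y_1,Y_2\in\cT$, do the equations
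\begin{equation}\label{eq:problem}
f_{X,\lambda}(\zeta_1)=Y_1,\qquad f_{X,\lambda}(\zeta_2)=Y_2
\end{equation}
have a solution $(X,\lambda)$, and is it unique? Thurston's theorem answers the question for real $\zeta_1,\zeta_2$, and the theorem of Dumas and Wolf answers it when one of the two times is real and the other one lies vertically above it. To our knowledge no other case was known. We give the answer for all times.

Let $d_\cT=\frac12\log K$ be the Teichm\"uller distance and $\|\cdot\|$ its infinitesimal form. Let $d_\Hy$ be the distance of the metric $|d\zeta|/(2\im\zeta)$. For distinct points of $\Hb$, at least one of which is real, we put $d_\Hy=\infty$. By Royden's theorem \cite{roy}, holomorphic maps $\Hy\to\cT$ do not increase distances. Apart from the case of equality, this turns out to be the only obstruction.

\begin{theorem}\label{th:main1}
Let $\zeta_1,\zeta_2\in\Hb$ be distinct. The equations \eqref{eq:problem} have a solution if and only if
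\begin{equation}\label{eq:schwarz}
d_\cT(Y_1,Y_2)<d_\Hy(\zeta_1,\zeta_2).
\end{equation}
The solution is unique, and $(X,\lambda)\mapsto(Y_1,Y_2)$ is a homeomorphism from $\cT\times\ML$ onto the subset of $\cT\times\cT$ defined by \eqref{eq:schwarz}.
\end{theorem}

For instance, if $\zeta\in\Hb$ is any nonzero number, then every $Y$ is reached from every $X$ at time $\zeta$ along a unique measured lamination. If $0<s<t$, then $Y_1=\gr_{s\lambda}X$ and $Y_2=\gr_{t\lambda}X$ can be solved, and solved uniquely, exactly when the dilatation of the Teichm\"uller map from $Y_1$ to $Y_2$ is less than $t/s$.

The two times may also come together. The next statement is the complex form of Kerckhoff's theorem \cite{ker:analytic} that every tangent vector of $\cT$ is tangent to a unique earthquake path.

\begin{theorem}\label{th:main2}
For every $\zeta\in\Hy$ the map $(X,\lambda)\mapsto f_{X,\lambda}'(\zeta)$ is a homeomorphism from $\cT\times\ML$ onto the subset
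$$
\{u\in T\cT;\ \|u\|<1/(2\im\zeta)\}
$$
of the tangent bundle.
\end{theorem}

The interpolation problems with equality in the Schwarz lemma are solved by Teichm\"uller disks. Gupta \cite{gup} showed that a complex twist along a simple closed geodesic is asymptotic to such a disk. We will see in Section~\ref{sec:flow} that the Teichm\"uller disks are precisely the boundary points of the space of all complex earthquakes. In this way the horocycle flow appears as the continuous extension of the earthquake flow.

On the way we prove the following theorem, which contains the case $Y_1=Y_2$ of Theorem~\ref{th:main1}.

\begin{theorem}\label{th:embed}
If $\lambda\neq0$, then $f_{X,\lambda}:\Hb\to\cT$ is injective and its derivative vanishes nowhere.
\end{theorem}

Our argument rests on the symplectic duality of twists and lengths. This goes back to Wolpert \cite{wol:fn,wol:amj}, and we use it in the form given to it by Bonahon and S\"ozen for shearing coordinates \cite{bon:shear,s-b}. From Dumas and Wolf we take the idea of combining the Scannell--Wolf theorem with Bonahon's complex linear formula for the derivative of grafting. On the infinitesimal level this is all that is needed when one of the times is real. For two non-real times we use a new ingredient: each complex earthquake has a holomorphic period map with values in a Siegel half space. If a first variation of the complex earthquake vanished twice, then a diagonal entry of the period matrix would have two fixed points, and the Schwarz lemma rules this out. Since $\ML$ has no natural smooth structure, we pass to the global statement by counting local degrees.

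\section{Projective structures and transverse cocycles}\label{sec:prelim}
We set $N=3g-3$ and regard $\cT$ as a domain in $\C^N$ by a Bers embedding. We identify $\ML$ with $\R^{2N}$ by a positively homogeneous homeomorphism which is piecewise linear in train track weights, for example by Dehn--Thurston coordinates \cite{p-h}. Thus $\cT\times\ML$ is a domain in $\R^{4N}$.

Let $\cP$ be the complex manifold of marked complex projective structures on $S$; see \cite{dum} for the standard facts which follow. The forgetful map $\pi:\cP\to\cT$ is a holomorphic submersion, whose fiber over $Y$ is an affine space over the holomorphic quadratic differentials on $Y$. The holonomy map $\hol:\cP\to\cR$ is locally biholomorphic, where $\cR$ is the manifold of conjugacy classes of non-elementary homomorphisms $\pi_1(S)\to PSL(2,\C)$. Projective grafting $(Z,\beta)\mapsto\Gr_\beta Z$ is a homeomorphism from $\cT\times\ML$ to $\cP$, and $\gr=\pi\circ\Gr$. The structure $\Gr_0Z$ is the Fuchsian one. We write
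$$
F_{X,\lambda}(x+iy)=\Gr_{y\lambda}(\tw_{x\lambda}X),
$$
so that $f_{X,\lambda}=\pi\circ F_{X,\lambda}$. This map is continuous in $(X,\lambda,\zeta)\in\cT\times\ML\times\Hb$ and holomorphic in $\zeta\in\Hy$ \cite[Section~2]{mcm}.

\begin{theorem}[{Scannell--Wolf \cite{s-w}; see also \cite[Theorem~1.2]{d-w}}]\label{th:sw}
For every $\beta\in\ML$ the map $\gr_\beta:\cT\to\cT$ is a real analytic diffeomorphism.
\end{theorem}

The cup product and the trace form define Goldman's holomorphic symplectic form $\omega^G$ on $\cR$. On the Fuchsian locus it is a nonzero constant multiple of the Weil--Petersson K\"ahler form $\omega^{WP}$ \cite{gol}. The following fact is well known (cf.\ \cite{kaw}).

\begin{lemma}\label{le:lagr}
The form $\hol^*\omega^G$ vanishes on the fibers of $\pi$.
\end{lemma}
\begin{proof}
Let $\varphi(z)dz^2$ be tangent to a fiber, where $z$ is a projective coordinate. Up to a constant factor, its image under $d\hol$ is the class of the $1$-form
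$$
\varphi(z)\begin{pmatrix}z&-z^2\\1&-z\end{pmatrix}dz
$$
with values in the flat adjoint bundle \cite{hub}. Two such forms are of type $(1,0)$ on the same Riemann surface, so their wedge product is zero.
\end{proof}

Now let $\Lambda$ be a maximal geodesic lamination. Its real transverse cocycles form a vector space $\cH$ of dimension $2N$, which contains every measured lamination with support in $\Lambda$. We put $\cH_\C=\cH\oplus i\cH$. We need the following results. The first three are due to Bonahon \cite{bon:shear,bon:var} (see also \cite[Section~3]{d-w}), and the last one is due to S\"ozen and Bonahon \cite{s-b}.
\begin{itemize}
\item[(i)] The shearing cocycle is a real analytic diffeomorphism $\sigma$ from $\cT$ onto an open convex cone $\cC\subset\cH$. If $\lambda\in\ML$ has support in $\Lambda$, then $\sigma(\tw_{x\lambda}Z)=\sigma(Z)+x\lambda$.
\item[(ii)] The shear-bend construction associates to each $u\in\cC+i\cH$ a conjugacy class $R(u)$ of representations. The map $R$ is locally biholomorphic on the open set where its values lie in $\cR$. If $\beta\in\ML$ has support in $\Lambda$, then
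\begin{equation}\label{eq:shearbend}
\hol(\Gr_\beta Z)=R(\sigma(Z)+i\beta).
\end{equation}
\item[(iii)] Thurston's intersection form $\tau$ on $\cH$ is symplectic. There is a constant $c_0\neq0$ such that the hyperbolic length of every $\lambda\in\ML$ with support in $\Lambda$ is
\begin{equation}\label{eq:length}
\ell_\lambda(Z)=c_0\,\tau(\sigma(Z),\lambda).
\end{equation}
\item[(iv)] The form $\sigma^*\tau$ is a nonzero constant multiple of $\omega^{WP}$.
\end{itemize}
Here the overall sign of the shear-bend cocycle is chosen to fit the direction of twisting in \eqref{eq:eq}. We rescale $\tau$ so that $\sigma^*\tau=\omega^{WP}$, where $\omega^{WP}(\xi,i\xi)>0$ for $\xi\neq0$, and we extend it to a complex bilinear form on $\cH_\C$.

Let $\Omega$ be the component of $R^{-1}(\cR)$ which contains $\cC$. By \eqref{eq:shearbend} it contains all points $\sigma(Z)+i\beta$ as above. The holomorphic $2$-forms $R^*\omega^G$ and $\tau$ agree up to a constant factor along the open subset $\cC$ of $\cH$. By the identity theorem,
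\begin{equation}\label{eq:goldman}
R^*\omega^G=c_1\tau\quad\text{on }\Omega,\qquad c_1\neq0.
\end{equation}

\section{Positivity of the vertical spaces}\label{sec:pos}
We keep the maximal lamination $\Lambda$ fixed.

\begin{definition}
For $Z\in\cT$ and $\beta\in\ML$ with support in $\Lambda$, let
$$
P_{Z,\beta}=d\pi\circ(d\hol)^{-1}\circ dR:\cH_\C\longrightarrow\C^N,
$$
where $dR$ is taken at $\sigma(Z)+i\beta$ and the other differentials are taken at $\Gr_\beta Z$. The kernel $L_{Z,\beta}$ of $P_{Z,\beta}$ is called the vertical space.
\end{definition}

The map $P_{Z,\beta}$ is complex linear and surjective, so the vertical space has dimension $N$. On $\cH_\C$ we consider the Hermitian form $h(u,w)=i\,\tau(u,\ol w)$. For $a,b\in\cH$ and $\zeta\in\C$ we have
\begin{equation}\label{eq:h}
h(a+\zeta b,a+\zeta b)=2\,\tau(a,b)\im\zeta .
\end{equation}

\begin{proposition}\label{pr:pos}
The form $h$ is positive definite on $L_{Z,\beta}$. In particular, $P_{Z,\beta}(a)\neq0$ for every nonzero real cocycle $a$.
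\end{proposition}
\begin{proof}
Write $L=L_{Z,\beta}$. Differentiating \eqref{eq:shearbend} with respect to $Z$ gives
\begin{equation}\label{eq:real}
P_{Z,\beta}\circ d\sigma=d\gr_\beta .
\end{equation}
So $L\cap\cH=0$ by Theorem~\ref{th:sw}. The space $L\cap\ol L$ is spanned by its real vectors, hence $L\cap\ol L=0$.

By Lemma~\ref{le:lagr} and \eqref{eq:goldman}, the space $L$ is Lagrangian for $\tau$, and so is $\ol L$. A vector in the radical of $h|_L$ is $\tau$-orthogonal to $\ol L$ and therefore lies in $L\cap\ol L$. Thus $h|_L$ is nondegenerate.

This applies to all spaces of the continuous family $L_{Z,t\beta}$, $0\leq t\leq1$. Hence the signature does not depend on $t$, and we may assume $\beta=0$. Then $\gr_\beta$ is the identity, and \eqref{eq:real} shows that $L$ consists of the vectors $u=d\sigma(\xi)+i\,d\sigma(i\xi)$ with $\xi\in\C^N$. By \eqref{eq:h},
$$
h(u,u)=2\,\omega^{WP}(\xi,i\xi)>0\qquad\text{for }\xi\neq0.
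$$
This proves the proposition.
\end{proof}

If $(X,\lambda)$ is given and $\Lambda$ contains the support of $\lambda$, we write $P_\zeta$ and $L_\zeta$ for the map and the vertical space which belong to $(\tw_{x\lambda}X,y\lambda)$, where $\zeta=x+iy$. By (i) and (ii),
\begin{equation}\label{eq:line}
\hol(F_{X,\lambda}(\zeta))=R(\sigma(X)+\zeta\lambda).
\end{equation}
It follows that $P_\zeta$ is continuous on $\Hb$ and holomorphic on $\Hy$.

\begin{proof}[Proof of Theorem~\ref{th:embed}]
Choose $\Lambda$ containing the support of $\lambda$. By \eqref{eq:line} and Proposition~\ref{pr:pos}, we have $f_{X,\lambda}'(\zeta)=P_\zeta(\lambda)\neq0$.

Fix $Y\in\cT$. For $y\geq0$ let $Z_y$ be the unique solution of $\gr_{y\lambda}Z_y=Y$. By \eqref{eq:shearbend} the map $(Z,y)\mapsto\gr_{y\lambda}Z$ is real analytic, up to and including $y=0$. By Theorem~\ref{th:sw} and the implicit function theorem, $Z_y$ is differentiable in $y$. The cocycle $a=d\sigma(Z_y)/dy$ satisfies $a+i\lambda\in L_{Z_y,y\lambda}$, so $\tau(a,\lambda)>0$ by Proposition~\ref{pr:pos} and \eqref{eq:h}. Now \eqref{eq:length} shows that $y\mapsto\ell_\lambda(Z_y)$ is strictly monotone.

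Suppose that $f_{X,\lambda}(x_j+iy_j)=Y$ for $j=1,2$. Then $Z_{y_j}=\tw_{x_j\lambda}X$. An earthquake along $\lambda$ preserves $\ell_\lambda$, so $y_1=y_2$. Hence $\tw_{x_1\lambda}X=\tw_{x_2\lambda}X$, and $x_1=x_2$ by the uniqueness part of the earthquake theorem.
\end{proof}

\section{Families of complex earthquakes}\label{sec:fam}
We now vary the pair $p=(X,\lambda)$, and we write $f_p$ and $F_p$ for the maps defined above. For pure grafting the first variation was found by Bonahon \cite[Theorem~3 and Proposition~5]{bon:var}; see also \cite[Sections~2 and~3]{d-w}. In our notation his result reads as follows.

Let $v=(\xi,\eta)\in\C^N\times\R^{2N}$. The one-sided derivative of the path $\lambda+t\eta$ at $t=0$ is a transverse cocycle $b$ for a suitable maximal lamination $\Lambda$ containing the support of $\lambda$, and $b=0$ only if $\eta=0$ \cite{bon:hoelder}. The lamination $\Lambda$ depends on $\eta$. Put $a=d\sigma(\xi)$, the differential being taken at $X$. If $t_n\downarrow0$ and $v_n\to v$, then for every $y>0$
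\begin{equation}\label{eq:bonahon}
\frac{f_{p+t_nv_n}(iy)-f_p(iy)}{t_n}\longrightarrow P_{iy}(a+iy\,b).
\end{equation}

We need this formula at all times, with uniform convergence.

\begin{proposition}\label{pr:var}
In this situation
$$
\frac{f_{p+t_nv_n}(\zeta)-f_p(\zeta)}{t_n}\longrightarrow P_\zeta(a+\zeta b)
$$
uniformly on compact subsets of $\Hb$.
\end{proposition}

It will follow by analytic continuation from a Lipschitz estimate. The counting argument in the proof of that estimate is modeled on \cite{bon:hoelder}.

\begin{lemma}\label{le:lip}
Let $p\in\cT\times\ML$ and $\zeta_0\in\Hb$. There are a disk $\Delta\subset\C$ centered at $\zeta_0$ and a constant $C$ such that, for all $p'$ near $p$, the map $f_{p'}$ extends holomorphically to $\Delta$ and
$$
\sup_\Delta|f_{p'}-f_p|\leq C\,|p'-p| .
$$
\end{lemma}
\begin{proof}
The space $\ML$ is the union of finitely many closed cones, each of which consists of the nonnegative weights on a birecurrent train track \cite{p-h}. Every lamination near $\lambda$ lies in one of the cones which contain $\lambda$, and the weights are Lipschitz functions on each cone. So it is enough to treat laminations carried by one train track $\theta$. Below, the constants are uniform for $X$ in a compact set, for bounded weights $w$, and for bounded $\zeta\in\C$.

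We first recall the holonomy of a complex earthquake along a multicurve (cf.\ \cite{e-m,mcm}). Choose Fuchsian representations $\rho_X:\pi_1(S)\to SL(2,\R)$ which depend continuously on $X$. The bi-infinite train paths of the lift $\tilde\theta$ to the universal covering are uniform quasigeodesics. For an oriented path $c$, let $A_X(c)\in\mathfrak{sl}(2,\R)$ generate the unit speed translation along the geodesic with the same endpoints. For paths through a fixed branch, $A_X(c)$ is bounded, and there is an $\alpha>0$ such that
\begin{equation}\label{eq:hoelder}
|A_X(c)-A_X(c')|\leq Ce^{-\alpha n}
\end{equation}
whenever $c$ and $c'$ agree for $n$ steps on both sides of this branch.

Fix a point $o$ outside $\tilde\theta$. For each $\gamma$ in a finite generating set of $\pi_1(S)$, choose an arc from $o$ to $\gamma o$ which crosses branches $e_1,\ldots,e_m$ transversally, in this order. Let $w$ be a rational weight, so that it represents a weighted multicurve. Replace every branch $e$ by a rectangle of width $w(e)$, foliated lengthwise, and glue the rectangles at the switches. With finitely many exceptions, a number $s\in(0,w(e_k))$, measured along the arc, specifies a leaf and thereby a train path $c_k^w(s)$ through $e_k$. We orient all these paths so that they cross the arc from the same side, which is determined by the direction of twisting. Let $U_k$ be the value at $s=w(e_k)$ of the solution of
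\begin{equation}\label{eq:ode}
U'(s)=\zeta\,U(s)\,A_X(c_k^w(s)),\qquad U(0)=I.
\end{equation}
This is the ordered product of the complex translations along the leaves met in $e_k$. For $\zeta\in\Hb$, the holonomy of $F_{X,w}(\zeta)$ is the class of the homomorphism given by
$$
\rho_{X,w,\zeta}(\gamma)=U_1\cdots U_m\,\rho_X(\gamma).
$$
These matrices are continuous in $X$ and entire in $\zeta$.

Let $w'$ be a second rational weight, and put $\varepsilon=|w-w'|$. We compare the leaves for $w$ and for $w'$ which have the same parameter $s$ in $e_k$. When a leaf leaves a rectangle, the next branch is determined by the position of its transverse coordinate relative to finitely many thresholds, and the coordinate changes by a map $s\mapsto\pm s+\mathrm{const}$. The thresholds and the constants are linear functions of the weights, which depend only on $\theta$. So if the two leaves have followed the same branches for $n$ steps, their coordinates differ by at most $C(n+1)\varepsilon$. They can separate at the next step only if the coordinate of the $w$-leaf lies within $C'(n+1)\varepsilon$ of a threshold.

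Up to finitely many points, the passage to the next rectangle is a measure preserving bijection of the disjoint union of the intervals $[0,w(e)]$, taken over the oriented branches of $\theta$. Hence the set of those $s$ for which the leaves separate after exactly $n$ steps, in one of the two directions, has measure at most $C''(n+1)\varepsilon$. With \eqref{eq:hoelder} we obtain
$$
\int_0^{\min(w(e_k),w'(e_k))}\big|A_X(c_k^w(s))-A_X(c_k^{w'}(s))\big|\,ds
\leq C\varepsilon\sum_{n\geq0}(n+1)e^{-\alpha n}.
$$
Gronwall's inequality, applied to \eqref{eq:ode}, now gives
\begin{equation}\label{eq:lip}
|\rho_{X,w,\zeta}(\gamma)-\rho_{X,w',\zeta}(\gamma)|\leq C\,|w-w'| .
\end{equation}
Rational weights are dense in the cone. So $\rho_{X,w,\zeta}$ extends to all weights, is continuous in all variables and entire in $\zeta$, and still satisfies \eqref{eq:lip}. By continuity it represents $\hol(F_{X,w}(\zeta))$ for $\zeta\in\Hb$.

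For $(X',w',\zeta)$ near $(X,\lambda,\zeta_0)$ these representations are non-elementary. Composing their classes with the local inverse of $\hol$ at $F_p(\zeta_0)$ and with $\pi$, we obtain the holomorphic extension of $f_{X',w'}$ to a small disk $\Delta$. On this disk $|f_{X',w'}-f_{X',\lambda}|\leq C|w'-\lambda|$ by \eqref{eq:lip}, and $|f_{X',\lambda}-f_{X,\lambda}|\leq C|X'-X|$ by \eqref{eq:line}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:var}]
Cover $\Hb$ by countably many disks as in Lemma~\ref{le:lip}. By Montel's theorem, every subsequence of the difference quotients has a further subsequence which converges uniformly on compact subsets of $\Hb$. The limit is continuous on $\Hb$ and holomorphic on $\Hy$. By \eqref{eq:bonahon} it equals $P_\zeta(a+\zeta b)$ on the positive imaginary axis, and hence everywhere.
\end{proof}

\section{Zeros of the first variation}\label{sec:zeros}
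The next proposition is the infinitesimal form of uniqueness. By Proposition~\ref{pr:pos}, $\zeta\mapsto L_\zeta$ is a holomorphic curve of positive Lagrangian subspaces, that is, a curve in a Siegel half space. We apply the Schwarz lemma to a diagonal entry of the corresponding period matrix. For the periods of Jacobians along Teichm\"uller disks, such entries are used in \cite{mcm:hilbert}.

\begin{proposition}\label{pr:zeros}
Let $(X,\lambda)\in\cT\times\ML$, let $\Lambda$ be a maximal lamination containing the support of $\lambda$, and let $a,b\in\cH$ be not both zero. Then
$$
J(\zeta)=P_\zeta(a+\zeta b)
$$
has at most one zero in $\Hb$, counted with multiplicity.
\end{proposition}
\begin{proof}
If $a$ and $b$ are linearly dependent, then $a+\zeta b=(r+s\zeta)e$ with a nonzero $e\in\cH$ and $(r,s)\in\R^2\setminus\{0\}$. Since $P_\zeta(e)$ never vanishes, the claim follows.

Let $a$ and $b$ be independent, and assume that $J$ has a zero. At any zero $\zeta$, the vector $a+\zeta b$ is a nonzero element of $L_\zeta$, so $\tau(a,b)\im\zeta>0$ by Proposition~\ref{pr:pos} and \eqref{eq:h}. Thus all zeros lie in $\Hy$, and $\tau(a,b)>0$. After multiplying $a$ and $b$ by the same positive number, we have $\tau(a,b)=1$. We complete $a_1=a$ and $b_1=b$ to a basis $a_1,\ldots,a_N,b_1,\ldots,b_N$ of $\cH$ with
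$$
\tau(a_j,b_k)=\delta_{jk},\qquad\tau(a_j,a_k)=\tau(b_j,b_k)=0 .
$$

The form $h$ vanishes on the complex span $B$ of $b_1,\ldots,b_N$. Hence $B\cap L_\zeta=0$, and $P_\zeta|_B$ is an isomorphism for every $\zeta\in\Hb$. So $L_\zeta$ contains a unique vector of the form
$$
u(\zeta)=a_1+\sum_{k=1}^N\Pi_k(\zeta)\,b_k,
$$
and the functions $\Pi_k$ are continuous on $\Hb$ and holomorphic on $\Hy$. We have
$$
0<h(u(\zeta),u(\zeta))=2\im\Pi_1(\zeta)\qquad\text{for all }\zeta\in\Hb .
$$
Therefore $\Pi_1$ maps $\Hy$ into itself. It is not the identity, because $\im\Pi_1(0)>0$. By the Schwarz lemma, $\zeta-\Pi_1(\zeta)$ has at most one zero in $\Hy$, counted with multiplicity. Finally, since $P_\zeta(u(\zeta))=0$,
$$
(P_\zeta|_B)^{-1}J(\zeta)=(\zeta-\Pi_1(\zeta))\,b_1-\sum_{k=2}^N\Pi_k(\zeta)\,b_k .
$$
So a zero of $J$ is a zero of $\zeta-\Pi_1(\zeta)$ of at least the same order.
\end{proof}

\section{Complex earthquakes and Teichm\"uller disks}\label{sec:teich}
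We use the case of equality in Royden's Schwarz lemma, which is due to Earle, Kra and Krushkal \cite{ekk}. If a holomorphic map $f:\Hy\to\cT$ preserves the distance of one pair of distinct points, or the norm of one nonzero tangent vector, then it is an isometric embedding.

A complex earthquake extends continuously to the real axis, so it is not an isometric embedding. Hence
\begin{equation}\label{eq:strict}
d_\cT(f_p(\zeta_1),f_p(\zeta_2))<d_\Hy(\zeta_1,\zeta_2),\qquad
\|f_p'(\zeta)\|<\frac1{2\im\zeta}
\end{equation}
for all distinct $\zeta_1,\zeta_2\in\Hb$ and all $\zeta\in\Hy$.

Let $\Ext(\lambda,Y)$ denote extremal length. It is continuous on $\ML\times\cT$, homogeneous of degree two in $\lambda$, and positive for $\lambda\neq0$. It also satisfies
\begin{equation}\label{eq:kerckhoff}
\Ext(\lambda,Y)\leq e^{2d_\cT(Y,Y')}\Ext(\lambda,Y'),
\end{equation}
see \cite{ker:asym}. The following estimate is known (cf.\ \cite{tan} and \cite[Section~6]{d-w}).

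\begin{lemma}\label{le:ext}
Let $\ell=\ell_\lambda(X)$ and $y=\im\zeta>0$. Then
$$
\frac{\ell^2}{y\ell+4\pi(g-1)}\leq\Ext(\lambda,f_{X,\lambda}(\zeta))\leq\frac{\ell}{y}.
$$
\end{lemma}
\begin{proof}
By continuity we may assume that $\lambda$ is a simple closed geodesic $\gamma$ with weight $w$. The grafted surface contains a flat cylinder of circumference $\ell/w$ and height $yw$, which gives the upper bound. Its piecewise hyperbolic and flat metric has area $y\ell+4\pi(g-1)$. Collapsing the cylinder does not increase lengths, so every curve homotopic to $\gamma$ has length at least $\ell/w$. This gives the lower bound.
\end{proof}

\begin{proposition}\label{pr:compact}
Let $p_n=(X_n,\lambda_n)$ and $f_n=f_{p_n}$. Assume that $f_n(\zeta_1)$ stays in a compact subset of $\cT$ for some $\zeta_1\in\Hb$.
\begin{itemize}
\item[(i)] If $\lambda_n$ is bounded, then $p_n$ has a subsequence which converges in $\cT\times\ML$.
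\item[(ii)] If $\lambda_n\to\infty$ and $\zeta_1\in\R$, then $f_n(\zeta)$ leaves every compact subset of $\cT$, for each $\zeta\in\Hb$ different from $\zeta_1$.
\item[(iii)] If $\lambda_n\to\infty$ and $\zeta_1\in\Hy$, then a subsequence of $f_n$ converges locally uniformly on $\Hy$ to a holomorphic isometric embedding.
\end{itemize}
\end{proposition}
\begin{proof}
(i) By Theorem~\ref{th:sw}, the map $(X,\lambda)\mapsto(f_{X,\lambda}(\zeta_1),\lambda)$ is a continuous bijection of $\cT\times\ML$. By invariance of domain it is a homeomorphism.

(ii) For real $\zeta$ we have $f_n(\zeta)=\tw_{(\zeta-\zeta_1)\lambda_n}f_n(\zeta_1)$. The claim follows because, by the earthquake theorem and invariance of domain, both maps $(Z,\mu)\mapsto(Z,\tw_{\pm\mu}Z)$ are homeomorphisms from $\cT\times\ML$ to $\cT\times\cT$. Now let $\zeta\in\Hy$. We have $\ell_{\lambda_n}(X_n)=\ell_{\lambda_n}(f_n(\zeta_1))\leq C|\lambda_n|$. If $f_n(\zeta)$ stayed in a compact set along a subsequence, then $\Ext(\lambda_n,f_n(\zeta))\geq|\lambda_n|^2/C$ along this subsequence. This contradicts the upper bound of Lemma~\ref{le:ext}.

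(iii) Here $\Ext(\lambda_n,f_n(\zeta_1))\to\infty$, so $\ell_n=\ell_{\lambda_n}(X_n)\to\infty$ by Lemma~\ref{le:ext}. For $\mu_n=\lambda_n/\sqrt{\ell_n}$ the same lemma gives
$$
\Ext(\mu_n,f_n(\zeta))\longrightarrow1/\im\zeta\qquad\text{for all }\zeta\in\Hy .
$$
Taking $\zeta=\zeta_1$, we see that $\mu_n$ is bounded. The maps $f_n$ are $1$-Lipschitz, and closed balls in $\cT$ are compact. So after passing to a subsequence, $\mu_n\to\mu$ and $f_n$ converges locally uniformly to a holomorphic map $f:\Hy\to\cT$ with $\Ext(\mu,f(\zeta))=1/\im\zeta$. By \eqref{eq:kerckhoff},
$$
d_\cT(f(i),f(2i))\geq\tfrac12\log2=d_\Hy(i,2i).
$$
Hence $f$ is an isometric embedding.
\end{proof}

\section{Computation of the degree}\label{sec:degree}
We treat Theorems~\ref{th:main1} and~\ref{th:main2} together. Let $\cK$ be the set of all pairs $c=(\zeta_1,\zeta_2)\in\Hb\times\Hb$, except for the pairs of two equal real numbers. It is path connected. For $c\in\cK$ we define
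$$
\Psi_c:\cT\times\ML\to\C^N\times\C^N,\qquad
\Psi_c(p)=\Big(f_p(\zeta_1),\ \frac{f_p(\zeta_2)-f_p(\zeta_1)}{\zeta_2-\zeta_1}\Big),
$$
where the quotient means $f_p'(\zeta_1)$ if $\zeta_1=\zeta_2$. This map is continuous in $(c,p)$; near the diagonal this follows from Cauchy's formula.

If $\zeta_1\neq\zeta_2$, let $\cU_c$ be the set of all points $(Y_1,(Y_2-Y_1)/(\zeta_2-\zeta_1))$ for which $Y_1,Y_2\in\cT$ satisfy \eqref{eq:schwarz}. If $\zeta_1=\zeta_2$, let $\cU_c\subset T\cT=\cT\times\C^N$ be the set in Theorem~\ref{th:main2}. In both cases $\cU_c$ is open in $\C^{2N}$. It is connected, because each of its points can be joined to $\cT\times\{0\}$, by moving $Y_2$ along a geodesic to $Y_1$ or by shrinking the tangent vector. By \eqref{eq:strict}, the map $\Psi_c$ takes its values in $\cU_c$.

\begin{proof}[Proof of Theorems~\ref{th:main1} and~\ref{th:main2}]
We have to show that $\Psi_c:\cT\times\ML\to\cU_c$ is a homeomorphism for every $c\in\cK$.

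First, this map is proper. Suppose that $\Psi_c(p_n)$ converges to a point of $\cU_c$. If $\lambda_n\to\infty$ along a subsequence, then neither $\zeta_1$ nor $\zeta_2$ is real, by Proposition~\ref{pr:compact}(ii). By part (iii), the limit of $\Psi_c(p_n)$ then satisfies the Schwarz lemma with equality and so does not lie in $\cU_c$. Hence $\lambda_n$ is bounded, and $p_n$ has a convergent subsequence by part (i).

\smallskip
\noindent{\it Claim. There is an $\epsilon\in\{1,-1\}$ such that, for all $c\in\cK$ and all $p\in\cT\times\ML$, the point $p$ is isolated in its fiber under $\Psi_c$, and the local degree of $\Psi_c$ at $p$ equals $\epsilon$.}

\smallskip
\noindent{\it Proof of the claim.}
By the earthquake theorem, $\Psi_{(0,1)}$ is a homeomorphism onto $\cU_{(0,1)}$. Since $\cT\times\ML$ is connected, its local degree has the same value $\epsilon=\pm1$ at all points.

Fix $p$ and $c$, and join $(0,1)$ to $c$ by a path $c(s)$, $0\leq s\leq1$, in $\cK$. We assert that there is an $r>0$ such that
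\begin{equation}\label{eq:isolated}
\Psi_{c(s)}(p')\neq\Psi_{c(s)}(p)\qquad\text{for }0<|p'-p|\leq r,\quad 0\leq s\leq1 .
\end{equation}
Otherwise there are $t_n\downarrow0$, unit vectors $v_n\to v$, and $s_n\to s$ such that the map
$$
J_n=(f_{p+t_nv_n}-f_p)/t_n
$$
vanishes at both points of $c(s_n)$, to second order if they coincide. By Proposition~\ref{pr:var}, $J_n$ converges uniformly on compact subsets of $\Hb$ to $J(\zeta)=P_\zeta(a+\zeta b)$. Here $(a,b)\neq(0,0)$, because $v\neq0$. If the two points of $c(s)$ are distinct, then $J$ vanishes at both. If they coincide, then they lie in $\Hy$, the divided differences of $J_n$ converge to $J'$ there, and $J$ has a double zero. Both cases contradict Proposition~\ref{pr:zeros}.

This proves \eqref{eq:isolated}. In particular $p$ is isolated in its fiber. Moreover, $p'\mapsto\Psi_{c(s)}(p')-\Psi_{c(s)}(p)$ is a homotopy of maps from the sphere $|p'-p|=r$ to $\C^{2N}\setminus\{0\}$. So the local degrees of $\Psi_c$ and $\Psi_{(0,1)}$ at $p$ agree, and the claim follows.

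\smallskip
The fibers of $\Psi_c$ are compact and discrete, hence finite. The degree of a proper map to the connected manifold $\cU_c$ is the sum of the local degrees over any fiber. By the claim, all fibers over $\cU_c$ therefore have the same number of points. By Theorem~\ref{th:embed}, the fiber over $(Y,0)$ consists only of the point with $X=Y$ and $\lambda=0$. So $\Psi_c$ is bijective. Being continuous and proper, it is a homeomorphism.
\end{proof}

Taking both times on the imaginary axis, we obtain a description of the Teichm\"uller distance in terms of grafting.

\begin{corollary}
For all $Y_1,Y_2\in\cT$,
$$
d_\cT(Y_1,Y_2)=\tfrac12\log\inf\big\{t>1;\ Y_1=\gr_\lambda X\text{ and }Y_2=\gr_{t\lambda}X\text{ for some }(X,\lambda)\big\}.
$$
Every $t$ above the infimum is realized by exactly one pair $(X,\lambda)$.
\end{corollary}

\section{The earthquake flow and the horocycle flow}\label{sec:flow}
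We equip the space of holomorphic maps $\Hy\to\cT$ with the topology of locally uniform convergence. Let $\cE$ be the subset of complex earthquakes, and let $\cD$ be the subset of isometric embeddings. The elements of $\cD$ are the parameterized Teichm\"uller disks, and $f\mapsto2f'(i)$ is a bijection from $\cD$ onto the unit sphere bundle of $\cT$ (cf.\ \cite{roy,ekk}).

\begin{corollary}\label{cor:closure}
The closure of $\cE$ is the disjoint union $\cE\cup\cD$. The map $f\mapsto2f'(i)$ is a homeomorphism from this closure onto the closed unit ball bundle of the Teichm\"uller metric.
\end{corollary}
\begin{proof}
The set $\cE\cup\cD$ is closed by Proposition~\ref{pr:compact}(i) and (iii). On it, the map $f\mapsto2f'(i)$ is continuous, and it is a bijection onto the closed ball bundle by Theorem~\ref{th:main2}. It is proper by the Schwarz lemma and the Arzel\`a--Ascoli theorem, hence it is a homeomorphism. The open ball bundle is dense in the closed one, so $\cE$ is dense in $\cE\cup\cD$.
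\end{proof}

The translations $\zeta\mapsto\zeta+t$, $t\in\R$, act continuously on $\cE\cup\cD$ by composition. On $\cE$ this action is the earthquake flow $(X,\lambda)\mapsto(\tw_{t\lambda}X,\lambda)$, and on $\cD$ it is the Teichm\"uller horocycle flow. All the maps involved commute with the mapping class group. We obtain the following statement.

\begin{corollary}
The earthquake flow on $\cT\times\ML$ is conjugate, by a homeomorphism commuting with the mapping class group, to a flow on the open unit ball bundle of $\cT$. This flow extends continuously to the closed unit ball bundle, and its restriction to the boundary is the horocycle flow.
\end{corollary}

Mirzakhani \cite{mir} constructed a measurable conjugacy between the earthquake flow on laminations of length one and the horocycle flow. The relation found here is of a different kind. It is continuous, and the horocycle flow is reached only as the length of the lamination tends to infinity.

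\end{document}
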